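# UNIVERSALITY OF ACTIVATED SCALING FOR THE ONE-DIMENSIONAL CONTACT PROCESS IN A RANDOM ENVIRONMENT

Claude

*Autonomous unpublished manuscript*

The critical contact process on $\mathbb Z$ with i.i.d. rates is predicted to live on $n$ sites for a time $\exp(n^\psi)$. It has been disputed whether the exponents of this activated scaling depend on the strength of the disorder. We prove that they do not. For every law of the rates bounded away from $0$ and $\infty$, the exponent $\psi$ exists and equals $0$ or $1/2$. Whenever it is positive, logarithmic extinction times have a Brownian scaling limit, and the averaged survival probability is $(\log t)^{-(3-\sqrt5)/2+o(1)}$. The proof associates with an arbitrary environment an almost additive potential, whose descents give extinction times and whose ascents give crossing times. We show that $\psi=1/2$ for broad disorder, but do not decide whether $\psi=0$ can occur for a nonconstant environment.

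**1. Introduction.** The contact process is the basic model of a transition into an absorbing state. Its critical behavior is expected to change completely when the rates depend randomly on the position. Hooyberghs, Iglói and Vanderzande [11] studied the one-dimensional model with the renormalization group that Fisher [10] had solved for the random quantum Ising chain. For strong disorder they predicted *activated scaling*. Lengths $n$ and times $t$ should be related by $\log t\approx n^\psi$, and the survival probability should decay like $(\log t)^{-\gamma}$, with

$$\psi=\frac12,\qquad \gamma=\frac{3-\sqrt5}{2}. \tag{1.1}$$

The renormalization is perturbative and needs neighboring rates of very different orders. For weaker disorder, the numerical results of [11] gave exponents that vary with the disorder, and were compatible with either activated or power-law dynamics. Disorder-dependent exponents were also reported by Fallert and Taraskin [9]. On the other side, the simulations of Vojta and Dickison [20] and the renormalization argument of Hoyos [12] support (1.1) at every strength of disorder.

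Rigorous work has produced conditions for survival and extinction [13, 15, 19] and a phase of sublinear growth [3]; see [8] for a recent account. We know of no published proof of either value in (1.1).

In this paper we show that (1.1) is the only possible activated behavior, with no assumption on the strength of the disorder. In particular, activated scaling with continuously varying exponents does not occur.

1.1. *The model.* Let $(\delta_x)_{x\in\mathbb Z}$ and $(b_e)_{e\in\mathbb Z+1/2}$ be two independent i.i.d. sequences with values in $[e^{-A},1]$, where $A\ge1$. We identify the edge $\{x,x+1\}$ with its midpoint. An infected site $x$ recovers at rate $\delta_x$. As in [11, 12], the infection passes across the edge $e$ at rate $\lambda b_e$ in each direction.

We write $\mathbf P,\mathbf E$ for the environment, $P$ for the process in a fixed environment and $\mathbb P$ for the averaged law. Let $\xi_t$ be the infected set when initially only the origin is infected, and let

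$$\lambda_c\equiv\sup\{\lambda:\mathbb P(\xi_t\ne\varnothing\ \forall t)=0\}.$$

The homogeneous process has critical value in $[1,2]$ (see [14]), so $e^{-A}\le\lambda_c\le2e^A$.

1.2. *Lifetimes, crossing times and the potential.* Sites and edges together form the set $\frac12\mathbb Z$ of *columns*. An *interval* $I$ is a finite, possibly empty, set of consecutive columns, and $|I|$ is their number. A real interval is identified with the columns that it contains. We write $I_1I_2$ for the union of two adjacent disjoint intervals, with $I_1$ on the left.

Let $T^+(I)-1$ be the mean extinction time of the process restricted to the sites of $I$, started with all of them infected. Let $T^-(I)-1$ be the mean time that the infection needs to cross all edges of $I$. Here the left endpoint of the first edge is kept infected and all other sites start healthy. If $I$ has no site, respectively no edge, the corresponding $T$ equals $1$. Set

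$$H^\pm(I)\equiv\log T^\pm(I),\qquad R(I)\equiv H^+(I)\vee H^-(I).$$

For $h\ge0$ define

$$F^\pm_h(I)\equiv\max\sum_j\big(H^\pm(I_j)-h\big),\qquad X_h(I)\equiv F_h^-(I)-F_h^+(I). \tag{1.2}$$

The maximum is over all families, possibly empty, of disjoint intervals $I_j\subset I$. The number $X_h(I)$ will play the role of the increment of a potential across $I$.

1.3. *Main results.* The first theorem is deterministic.

THEOREM 1. *Suppose that all recovery and infection rates in an interval $\Lambda$ lie in $[e^{-A},1]$, and let $D\equiv50\log(|\Lambda|+A+100)$. Let $N\ge1$ and $\Gamma\ge200N^3D$. Assume that every family of disjoint intervals in $\Lambda$ with $R\ge\Gamma/2$ has fewer than $N$ members. Then, for all intervals contained in $\Lambda$,*

$$|X_\Gamma(I_1I_2)-X_\Gamma(I_1)-X_\Gamma(I_2)|\le2\Gamma, \tag{1.3}$$

$$|X_{h}(I)-X_\Gamma(I)|\le h\qquad\forall h\ge\Gamma, \tag{1.4}$$

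$$0\le H^\pm(I)-\max_{J\subset I}\big(\mp X_\Gamma(J)\big)\le2\Gamma. \tag{1.5}$$

In a critical random environment the potential is close to a Brownian motion. Given a continuous function $V$, we denote its largest descent and ascent on $I$ by

$$V^\downarrow(I)\equiv\max_{x\le y\text{ in }I}\big(V(x)-V(y)\big),\qquad V^\uparrow(I)\equiv\max_{x\le y\text{ in }I}\big(V(y)-V(x)\big).$$

Events indexed by $n$ hold *with overwhelming probability* if their complements have probability $O(n^{-p})$ for every $p$.

THEOREM 2. *Let $\lambda=\lambda_c$ and $\eta=10^{-4}$. There exist a constant $\sigma\ge0$ and a coupling of the environment with a standard two-sided Brownian motion $B$ such that $V\equiv\sigma B$ satisfies, with overwhelming probability,*

$$|H^+(I)-V^\downarrow(I)|+|H^-(I)-V^\uparrow(I)|\le n^{1/2-\eta}\qquad\forall I\subset[-n,n]. \tag{1.6}$$

Our main result is the following dichotomy. Let $\tau_n$ be the extinction time of the process on $\{1,\dots,n\}$ started with all sites infected, and let $T_n\equiv T^+([1,n])$.

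THEOREM 3. *Let $\lambda=\lambda_c$.*

(i) *If $\sigma=0$, then $\mathbf E\log T_n\le C(\chi)An^\chi$ for all $\chi>0$ and $n\ge1$. The constant depends only on $\chi$.*

(ii) *If $\sigma>0$, then $\mathbf E\log T_n\sim\sigma\sqrt{\pi n/2}$, the variable $\log\tau_n/(\sigma\sqrt n)$ converges in $\mathbb P$-law to $\max_{[0,1]}|B|$, and*

$$\mathbb P(\xi_t\neq\varnothing)=(\log t)^{-(3-\sqrt5)/2+o(1)}\qquad\text{as }t\to\infty. \tag{1.7}$$

*In particular, $\psi\equiv\lim_n\log(\mathbf E\log T_n)/\log n$ exists and belongs to $\{0,1/2\}$.*

Thus any polynomial growth of $\mathbf E\log T_n$, however slow and even along a subsequence, forces both exponents in (1.1). In fact it suffices that the bound in (i) fails for a single $n$. This shows that the second case occurs.

THEOREM 4. *For each $a>0$ there exists $A_0(a)$ such that $\sigma>0$ whenever $A\ge A_0(a)$ and $\operatorname{Var}\log(\delta_0/b_{1/2})\ge a^2A^2$.*

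REMARK 1. Constant environments have $\sigma=0$. We do not prove that $\sigma>0$ for every nonconstant law, as conjectured in [12, 20], and so we do not exclude the power-law scenario of [11]. According to the Harris criterion, that conjecture depends on the inequality $\nu_\perp<2$ for the correlation length exponent of the homogeneous process. We know of no proof of this inequality.

REMARK 2. If $H^+$ and $H^-$ were exactly the descent and ascent of a function, then $F_h^+$ and $F_h^-$ would be its truncated downward and upward variations. Their difference recovers increments up to an error $h$; see Łochowski [16]. The content of Theorem 1 is that such a function approximately exists. It is defined from the time scales themselves, since we have no formula for it in terms of the rates.

The strategy is as follows. The decimation rule of [10, 11] says that two clusters separated by a barrier act as one cluster, whose lifetime is the product of their lifetimes divided by the crossing time. We prove both inequalities in this rule, and in its dual, up to powers of the length. The main step is that every slow interval contains a subinterval whose two ends can be connected at prescribed times with only polynomial cost. Iterating the rule would accumulate errors, so we compare the derivatives of the convex functions $h\mapsto F_h^\pm$ instead. In a random environment, Theorem 1 then improves any bound $R\lesssim n^\chi$ with $\chi>1/2$. If $\sigma=0$, the improvement continues down to $\chi=0$.

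Section 2 contains the estimates for a fixed environment, and Section 3 the proof of Theorem 1. In Section 4 we study the fluctuations of the potential and prove all remaining statements except (1.7), which is proved in Section 5. Two planar arguments are given in the Appendix.

**2. Infection paths and dual paths.** In this section all rates lie in $[e^{-A},1]$. We use the graphical construction [14], with time in $\mathbb R$ running upward. Each site carries a Poisson process of recovery marks. Each edge carries two Poisson processes, of leftward and of rightward arrows.

A *$+$path* is an infection path. It moves upward on sites without meeting recovery marks, and it jumps along arrows. A *$-$path* lives on edges and has four moves:

- upward, as long as it meets no leftward arrow;
- downward, as long as it meets no rightward arrow;
- from $x-\frac12$ to $x+\frac12$, at a recovery mark of $x$;
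- from $x+\frac12$ to $x-\frac12$, at any time.

These are the usual contours of oriented percolation [6, 7]. For a sign $s$, the columns on which $s$-paths move vertically are called *$s$-lanes*. An *$s$-crossing* of $I$ is an $s$-path that begins with a rightward jump over the first $(-s)$-lane of $I$, ends with a rightward jump over the last one, and stays between these columns in the meantime. Its existence depends only on the marks in $I$. If $I$ has no $(-s)$-lane, a trivial crossing exists at every time.

Let $U^s(I,w)$ be the probability that an $s$-path runs from bottom to top in $I\times[0,w]$. Reversing time and exchanging the two kinds of arrows shows that $-$paths run from top to bottom with the same probability. We recall the proof of the following duality in the Appendix.

LEMMA 1. *The probability of a $(-s)$-crossing of $I$ within a given time window of length $w$ is $1-U^s(I,w)$. Infection paths cross the edges of $I$ from right to left with the same probability as from left to right.*

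It follows that $T^s(I)=1+\int_0^\infty U^s(I,w)\,dw$, which increases with $I$. By independence of disjoint windows, $U^s(I,w)$ is submultiplicative in $w$. Hence, as for extinction times in [17],

$$U^s(I,w)\le\frac{T^s(I)}w\quad(w>0),\qquad 1-U^s(I,w)\le\frac{2w}{T^s(I)}\quad(w\ge1). \tag{2.1}$$

We can force a crossing within time $|I|$ by asking for a suitable mark on the $j$th column to be crossed during $[j-1,j]$, and for the next lane to be unblocked during $[j-1,j+1]$. This has probability at least $e^{-(A+3)|I|}$, so

$$H^s(I)\le5A|I|. \tag{2.2}$$

2.1. *Extinction and survival.* Suppose that two infection paths run through a rectangle from bottom to top, and that infection paths cross it horizontally in both directions. Then we can *switch* from the first path to the second inside the rectangle. Indeed, either they meet, or one of the two crossings leads from the first to the second.

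LEMMA 2. (i) *Let $0\in I$, $I_-\subset I\cap(-\infty,0]$ and $I_+\subset I\cap[0,\infty)$. For $w\ge1$,*

$$P(\xi_w\ne\varnothing)\le\frac{T^+(I)}w+\frac{2w}{T^-(I_-)}+\frac{2w}{T^-(I_+)}.$$

(ii) *Let $I_1\subset\dots\subset I_m$, $w_1\ge1$ and $w_{i+1}\ge2w_i$. Outside an event of probability at most*

$$\sum_{i\le m}\frac{2w_i}{T^+(I_i)}+\sum_{i<m}\frac{4T^-(I_{i+1})}{w_i},$$

*there is an infection path in $I_m$ from time $0$ to time $w_m$ that stays in $I_1$ until time $w_1/2$. For $m=\infty$ one obtains an infinite path.*

PROOF. A path from the origin either stays in $I$ or crosses one of $I_\pm$. This and (2.1) give (i). For (ii), ask for a vertical path through each $I_i\times[0,w_i]$, and for crossings of $I_{i+1}$ in both directions during $[w_i/2,w_i]$. Use (2.1) and switch successively. □

2.2. *Merging.* For the rest of this section all intervals lie in $\Lambda$. Put $L\equiv|\Lambda|+A+100$, so that $D=50\log L$. By (2.1), (2.2) and submultiplicativity,

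$$T^s(I)\le e^{5L^2},\qquad U^s\big(I,L^4T^s(I)\big)\le e^{-L^3}. \tag{2.3}$$

LEMMA 3. *If $I_1,I_2\subset I$ are disjoint, then*

$$H^s(I)\ge H^s(I_1)+H^s(I_2)-H^{-s}(I)-D.$$

PROOF. Let $W=2T^s(I)$ and $w=L^4T^{-s}(I)$. It suffices to show that $T^s(I_1)T^s(I_2)\le128Ww$. This is clear if $W\le w$. Otherwise, cover $[0,W]$ by at most $2W/w$ consecutive windows of length $w$.

By (2.1) and (2.3), with probability at least $1/4$ there is a $(-s)$-crossing of $I$ during $[0,W]$, while no $(-s)$-path in $I$ spans a window. The crossing then lies in two consecutive windows. It contains crossings of $I_1$ and of $I_2$, and these depend on independent marks. Therefore

$$\frac14\le\frac{2W}w\cdot\frac{4w}{T^s(I_1)}\cdot\frac{4w}{T^s(I_2)}.\qquad\square$$

2.3. *Bridges.* For the converse inequality we must join crossings of different intervals. Fix $s$, and write $p\to q$ if an $s$-path leads from the space-time point $p$ to $q$. The next lemma is proved in the Appendix. Its point is that the bound does not involve the height of the rectangle, which will be exponentially large.

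LEMMA 4. *Consider paths in $[x,y]\times[-v,v]$, where $x<y$ are $s$-lanes. If $p,q$ are not on the lane $y$, then*

$$P(p\to q,\text{ but not without visiting }y)\le2\sup_uP\big(p\to(y,u)\big).$$

*If $p,q$ are not on the lane $x$, then*

$$P(p\to q,\text{ but not without visiting }x)\le2\sup_uP\big((x,u)\to q\big).$$

Let $x\le y$ be $s$-lanes, $h\ge0$ and $w=e^h$. We call $M=[x,y]$ an *$s$-bridge of height $h$* if the set

$$\Theta\equiv\big\{\theta\in[-w,w]:P\big((x,0)\to(y,\theta)\text{ in }M\times[-w,w]\big)\ge L^{-20}\big\}$$

has Lebesgue measure $|\Theta|\ge wL^{-20}$.

PROPOSITION 1. *If $h\ge0$ and $H^s(I)\ge h+D$, then $I$ contains an $s$-bridge of height $h$.*

PROOF. Put $n=|\Lambda|$, $v=w/4$ and $\varepsilon=L^{-6}$. For an $s$-lane $z\in M$ let

$$f_M(z,\theta)\equiv P\big((z,0)\to(z,\theta)\text{ in }M\times[-v,v]\big).$$

By (2.1), $U^s(I,v)\ge U^s(I,w)\ge1/2$. Let $0<\theta\le v/n$. Among the first visits of a bottom-to-top path to the times $0,\theta,\dots,n\theta$, two occur on the same lane. Hence

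$$n\sum_z\sum_{k=1}^nf_I(z,k\theta)\ge\frac12.$$

Integrating over $\theta$, we find a lane $z$ for which $G(M)\equiv v^{-1}\int_0^vf_M(z,\theta)\,d\theta$ satisfies $G(I)\ge1/(2n^4)$.

Choose $M=[x,y]\subset I$, with $s$-lanes $x\le z\le y$, so as to maximize $G(M)-\varepsilon(y-x)$. Then $G(M)\ge1/(2n^4)-\varepsilon n\ge\varepsilon$. If $y>z$, maximality gives $G(M)-G([x,y-1])\ge\varepsilon$. So for some $\theta$, with probability at least $\varepsilon$, the connection from $(z,0)$ to $(z,\theta)$ exists and needs the lane $y$. By Lemma 4 there is $u$ with

$$P\big((z,0)\to(y,u)\text{ in }M\times[-v,v]\big)\ge\varepsilon/3.$$

If $y=z$, this holds with $u=0$. The same argument at $x$, followed by a time shift, gives $u'$ with

$$P\big((x,u')\to(z,0)\text{ in }M\times[-2v,v]\big)\ge\varepsilon/3.$$

For fixed $s$, all connection events are monotone in the same direction. The Harris–FKG inequality therefore gives, for every $\theta\in[0,v]$,

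$$P\big((x,u')\to(y,\theta+u)\text{ in }M\times[-2v,2v]\big)\ge(\varepsilon/3)^2f_M(z,\theta).$$

Since $G(M)\ge\varepsilon$, we have $f_M(z,\theta)\ge\varepsilon/2$ on a set of measure at least $\varepsilon v/2$. Shifting time by $-u'$ completes the proof. □

PROPOSITION 2. *Let $M$ be an $s$-bridge of height $h$. Then:*

(i) $H^s(M)\ge h-D$.

(ii) *If $M'$ is an initial or a final segment of $M$, then $H^{-s}(M')\le(h\wedge H^s(M'))+D$.*

(iii) *If $I=I_1MI_2$, where $I_1,I_2$ may be empty, then*

$$\big(H^{-s}(I)-h\big)_+\le\big(H^{-s}(I_1)-h\big)_++\big(H^{-s}(I_2)-h\big)_++D.$$

PROOF. (i) Some $\theta\in\Theta$ has $|\theta|\ge wL^{-20}/3$. For this $\theta$ we have $L^{-20}\le U^s(M,|\theta|)\le T^s(M)/|\theta|$.

(ii) Let $M'$ be an initial segment containing a $(-s)$-lane. With probability at least $L^{-20}$, a path leads from $(x,0)$ to the lane $y$ in $M\times[-w,w]$. Stop it at its first jump over the last $(-s)$-lane of $M'$. By (2.3), outside an event of probability $2e^{-L^3}$, the stopped path stays within time distance $w'=L^4T^s(M')$ of $0$. So $M'$ is crossed in a fixed window of length $2(w\wedge w')$ with probability at least $L^{-20}/2$, and (2.1) applies. For a final segment, use the part of the path that begins with its last jump over the first $(-s)$-lane of $M'$.

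(iii) Put $T_j=T^{-s}(I_j)\vee w$. We assume $T_1\ge T_2$; otherwise exchange the roles of the two sides. Consider the $s$-crossings of $I_j$ whose vertical extent is at most $2T_j$. Those of $I_1$ end on the lane $x$, at a set of times $Z_1$. Those of $I_2$ start on the lane $y$, at a set of times $Z_2$. The sets $Z_1,Z_2$ are stationary. They are independent of each other and of the marks in $M$. By (2.1), $Z_j$ meets $[0,2T_j]$ with probability at least $1/2$.

The probability $\alpha$ that $Z_2$ meets $u+\Theta$ does not depend on $u$. If $Z_2$ meets $[0,2T_2]$, then it meets $u+\Theta$ for a set of $u\in[-w,2T_2+w]$ of measure at least $|\Theta|$. Hence $4T_2\alpha\ge|\Theta|/2$.

Now select $u_1\in Z_1\cap[0,2T_1]$, then $u_2\in Z_2\cap(u_1+\Theta)$, and then ask for a path from $(x,u_1)$ to $(y,u_2)$ in $M\times[u_1-w,u_1+w]$. All three steps succeed with probability at least $wL^{-40}/(16T_2)$. In that case $I$ has an $s$-crossing during $[-3T_1,5T_1]$. By (2.1),

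$$T^{-s}(I)\le256L^{40}\,T_1T_2/w.\qquad\square$$

A single $s$-lane is an $s$-bridge of height $0$, and one of the two columns at the junction of $I_1$ and $I_2$ is an $s$-lane. Thus (iii) implies, for both signs,

$$H^\pm(I_1I_2)\le H^\pm(I_1)+H^\pm(I_2)+D. \tag{2.4}$$

**3. Construction of the potential (proof of Theorem 1).** Assume the hypotheses of Theorem 1 and fix $I\subset\Lambda$. The function $h\mapsto F_h^s(I)$ is convex and piecewise linear. Its slope is $-n^s(h)$, where $n^s(h)$ is the size of an optimal family in (1.2). The integer $n^s(h)$ is nonincreasing, and is less than $N$ for $h\ge\Gamma/2$.

Put $g\equiv20ND$. We call $h\ge\Gamma$ *regular* if both $F^+$ and $F^-$ are linear on $[h-g,h+g]$. There are fewer than $2N$ break points above $\Gamma/2$. So the irregular $h\ge\Gamma$ form a set of measure at most $4Ng=80N^2D$.

LEMMA 5. *Let $h$ be regular and $n=n^s(h)$. There are disjoint intervals $P_1,\dots,P_n\subset I$, numbered from left to right, such that:*

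(a) $H^s(P_i)\ge h+g/2$ *and* $H^{-s}(P_i)\le h+D$;

(b) *between any two consecutive $P_i$ lies an interval with $H^{-s}\ge h-D$;*

(c) *every interval $J\subset I$ with $H^s(J)\ge h-D$ meets some $P_i$.*

PROOF. Choose a maximal family of disjoint $(-s)$-bridges of height $h$ in $I$. By Proposition 2(i) it has fewer than $N$ members. Let $G_j$ be the components of the rest of $I$. By maximality and Proposition 1, $H^{-s}(G_j)\le h+D$. Set

$$\phi(h')\equiv\sum_j\big(H^s(G_j)-h'\big)_+\le F^s_{h'}(I).$$

We claim that

$$F_h^s(I)\le\phi(h)+4ND. \tag{3.1}$$

Take an optimal family for $F^s_h(I)$. For each member $J$, enlarge $J$ to contain the bridges that it meets, and apply Proposition 2(iii) at each of these bridges. This bounds $H^s(J)-h$ by $\sum_j(H^s(J\cap G_j)-h)_+$, plus $D$ for each bridge met. Members and bridges form two families of disjoint intervals, so there are fewer than $2N$ such incidences.

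Fewer than $N$ of the pieces $J\cap G_j$ have $H^s>h$. Inside each $G_j$, merge these pieces from left to right by taking convex hulls. By Lemma 3, each merger lowers the sum of the quantities $H^s-h$ by at most $2D$. This proves (3.1).

On $[h-g,h+g]$ the function $F^s-\phi$ is concave and nonnegative. By (3.1) it is at most $8ND$ there. Its slopes on $[h-g/2,h+g/2]$ therefore have modulus at most $16ND/g<1$. Since they are integers, they vanish. So exactly $n$ of the $G_j$ have $H^s>h-g/2$, and these have $H^s\ge h+g/2$. We take them as the $P_i$. Then (a) and (b) hold.

By (3.1) and linearity, the family $(P_i)$ attains $F^s_{h-g}(I)$ up to $4ND$. An interval violating (c) could be added to it and would contribute at least $g-D>4ND$. This is impossible. □

LEMMA 6. *If $h$ is regular, then $|n^+(h)-n^-(h)|\le1$. If in addition $I$ is an $s$-bridge of height $h_0\ge h$, then $n^s(h)=n^{-s}(h)+1$.*

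PROOF. Let $P_1,\dots,P_n$ and $Q_1,\dots,Q_m$ be given by Lemma 5 for the signs $s$ and $-s$. Each of the $n-1$ intervals in (b) meets some $Q_j$, by (c). A $Q_j$ that meets two of them contains some $P_i$, which contradicts (a). So $m\ge n-1$, and by symmetry $n\ge m-1$.

Now let $I$ be an $s$-bridge of height $h_0\ge h$. We must show that $n\ge m+1$. For $m=0$ this follows from (c) and Proposition 2(i). For $m\ge1$, choose in each $Q_j$ a $(-s)$-bridge $M_j$ of height $h'=h+3D$. Since $H^{-s}(M_j)\ge h+2D$, no $P_i$ contains an $M_j$. By (c), it therefore suffices to show that each of the $m+1$ intervals into which the $M_j$ divide $I$ has $H^s\ge h-D$.

For the inner intervals this follows from (b). Let $J$ be the first interval. Let $I'=JM_1J'$ be the initial segment of $I$ that ends where $Q_1$ ends. By Proposition 2(ii),

$$H^s(I')\ge H^{-s}(Q_1)-D\ge h+g/2-D>h'+D.$$

On the other hand, $J'\subset Q_1$ gives $H^s(J')\le h'$. Proposition 2(iii), applied to $M_1$, now forces $H^s(J)>h'$. The last interval is treated in the same way. □

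PROOF OF THEOREM 1. At most one member of a family in $I_1I_2$ meets both parts. Splitting it by (2.4), we get

$$0\le F^s_\Gamma(I_1I_2)-F^s_\Gamma(I_1)-F^s_\Gamma(I_2)\le\Gamma+D.$$

This proves (1.3). The derivative of $X_h$ is $n^+(h)-n^-(h)$. By Lemma 6, $|X_h-X_\Gamma|\le h-\Gamma+80N^3D$, which proves (1.4).

Write $X^s_h\equiv F_h^s-F_h^{-s}$, so that $X^\pm_h=\mp X_h$. Let $J\subset I$ and $h=H^s(J)$. If $h\le\Gamma$, then $X^s_\Gamma(J)\le0$. Otherwise $X_h^s(J)\le0$, and (1.4) gives $X_\Gamma^s(J)\le h$. In both cases $X^s_\Gamma(J)\le H^s(I)$, which is the first inequality in (1.5).

For the second, we may assume that $h_0\equiv H^s(I)-D\ge\Gamma$, since otherwise $J=\varnothing$ suffices. Let $M\subset I$ be an $s$-bridge of height $h_0$. By Proposition 2(ii), $F^{-s}_{h_0}(M)\le ND$. Applying Lemma 6 to $M$, we obtain

$$X^s_\Gamma(M)=X^s_{h_0}(M)+\int_\Gamma^{h_0}\big(n^s(h)-n^{-s}(h)\big)\,dh\ge-ND+h_0-\Gamma-80N^3D.$$

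The right-hand side is at least $H^s(I)-2\Gamma$. □

**4. Fluctuations of the potential.** We return to the random environment, with $\lambda\in[e^{-A}/2,4e^A]$. Dividing all rates by $4e^A$ brings them into $[e^{-6A},1]$ and changes each $H^\pm$ by at most $A+2$. This does not affect our statements, and we assume it has been done.

An *$n$-block* is a union of $n$ consecutive cells $\{x,x+\frac12\}$. Disjoint blocks carry independent environments. In this section $\Lambda$ denotes an $n$-block and $\|\cdot\|_p$ is the norm of $L^p(\mathbf P)$. For $0<\chi\le1$ consider the property

$$\|R(\Lambda)\|_p\le K_pAn^\chi\qquad\forall n\ge1,\ p\ge2. \tag{$\mathrm H_\chi$}$$

By (2.2), $(\mathrm H_1)$ holds with an absolute constant. In Sections 4.1 and 4.2 the constants $C$ depend only on $\chi$, $p$ and the sequence $(K_p)$. In particular, they do not otherwise depend on the law of the environment.

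4.1. *Almost additivity and the critical point.* Assume $(\mathrm H_\chi)$ and put

$$\chi'\equiv\chi-\chi^2/20,\qquad\Gamma_n\equiv C_*An^{\chi'},$$

where $C_*=C_*(\chi)$ is large. For a $k$-block $J$ define $Y(J)\equiv X_{\Gamma_k}(J)$, and let $Y(\varnothing)=0$. Let $\Delta(\Lambda)$ be the smallest number such that

$$|Y(J_1J_2)-Y(J_1)-Y(J_2)|\le\Delta(\Lambda),\qquad\Big|H^\pm(I)-\max_{J\subset I}\big(\mp Y(J)\big)\Big|\le\Delta(\Lambda). \tag{4.1}$$

Here $J,J_1,J_2$ range over blocks in $\Lambda$, and $I$ over intervals in $\Lambda$.

LEMMA 7. *Under $(\mathrm H_\chi)$ we have $\|\Delta(\Lambda)\|_p\le CAn^{\chi'}$ for every $p$.*

PROOF. Let $m=\lceil n^{1-\chi/10}\rceil$. By Markov's inequality, the probability that some $m$-block in $\Lambda$ has $R\ge\Gamma_n/2$ is at most $Cn^{1-p\chi^2/20}$, for every $p$. Outside this event, any interval with $R\ge\Gamma_n/2$ has at least $2m$ columns. Theorem 1 then applies with $N=2n^{\chi/10}$ and $\Gamma=\Gamma_n$, provided that $C_*$ is large.

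Consequently, with overwhelming probability, Theorem 1 applies at level $\Gamma_k$ to every $k$-block $J\subset\Lambda$ with $k\ge n^{\chi'}$. For these blocks (1.4) gives $|Y(J)-X_{\Gamma_n}(J)|\le\Gamma_n$. For smaller blocks both terms have modulus at most $CAn^{\chi'}$, by (2.2). Finally, an interval becomes a block after removal of at most two columns. So (1.3) and (1.5) give $\Delta(\Lambda)\le CAn^{\chi'}$. On the exceptional event we use $\Delta(\Lambda)\le CAn$. □

Let $a_n$ and $s_n$ be the mean and standard deviation of $Y(\Lambda)$. By Lemma 7 and independence,

$$|a_{n+m}-a_n-a_m|+\big|s_{n+m}-(s_n^2+s_m^2)^{1/2}\big|\le CA(n+m)^{\chi'}. \tag{4.2}$$

If a sequence $(c_n)$ is additive up to $O((n+m)^\kappa)$ with $\kappa<1$, then $c_n/n$ converges [5]. So $a_n/n$ has a limit $\mu$. Summing (4.2) along $n,2n,4n,\dots$ gives

$$|a_n-\mu n|\le CAn^{\chi'}. \tag{4.3}$$

Next, split $\Lambda$ into $k=\lceil n^{\chi^2/40}\rceil$ blocks of sizes $n_i\in\{\lfloor n/k\rfloor,\lceil n/k\rceil\}$. By (4.1), $|Y(J)|\le R(J)+\Delta(J)$. Rosenthal's inequality therefore yields

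$$\|Y(\Lambda)-a_n\|_p\le C\Big(\sqrt k\,\max_is_{n_i}+k^{1/p}A(n/k)^\chi+kAn^{\chi'}\Big). \tag{4.4}$$

LEMMA 8. *Assume $(\mathrm H_\chi)$ with $\chi>1/2$, and let $c=(\chi-1/2)\chi^2/80$. Then*

$$\Big\|\max_{I\subset\Lambda}\big|H^\pm(I)-(\mp\mu)_+|I|/2\big|\Big\|_p\le CAn^{\chi-c}. \tag{4.5}$$

PROOF. Since $s_{n_i}\le CA(n/k)^\chi$, the bounds (4.3) and (4.4) give $\|Y(\Lambda)-\mu n\|_p\le CAn^{\chi-2c}$. The same bound holds for each of the at most $n^2$ blocks in $\Lambda$. Taking their maximum costs a factor $n^{2/p}$, and we may assume that $2/p\le c$. Now use (4.1). □

In particular, $\mu=\mu(\lambda)$ does not depend on the value of $\chi>1/2$ used to define it.

LEMMA 9. $\mu(\lambda_c)=0$.

PROOF. Take $\chi=1$. Each $T^\pm(I)$ is continuous in the rates, by dominated convergence. Hence $a_n$ is continuous in $\lambda$, and by (4.3) so is $\mu$.

If $\mu>0$, apply Lemma 2(i) to $[-n,n]$ and its two halves, with $w=e^{\mu n/2}$. By (4.5) the process dies out.

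If $\mu<0$, apply Lemma 2(ii) with $I_i=[-2^i,2^i]$ and $w_i=\exp(|\mu|2^i)$, starting from a large index. By (4.5) and the Borel–Cantelli lemma, the two series converge almost surely. So there is an infinite infection path. By stationarity, the process survives from the origin with positive $\mathbb P$-probability.

By continuity, either sign of $\mu(\lambda_c)$ would contradict the definition of $\lambda_c$. □

4.2. *The variance.* From now on $\lambda=\lambda_c$. Since $\mu=0$, Lemma 8 turns $(\mathrm H_\chi)$ into $(\mathrm H_{\chi-c})$. Finitely many iterations give $(\mathrm H_\chi)$ for any $\chi>1/2$, with $K_p$ depending only on $\chi$ and $p$.

Suppose that $(\mathrm H_\chi)$ holds for some $\chi\le0.51$, so that $\chi'<0.497$. By (1.4), the variables $Y(\Lambda)$ defined from two such values of $\chi$ differ by $O(An^{0.497})$ in $L^2$. In particular (4.3) holds with $\mu=0$ for each of them.

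We also know that $s_n\le CAn^{0.501}$. So by (4.2), $s_n^2$ is additive up to $O((n+m)^{0.998})$. Hence $s_n/\sqrt n$ has a limit $\sigma$, which does not depend on $\chi$. Summing (4.2) along $n,2n,4n,\dots$ gives

$$|s_n-\sigma\sqrt n|\le CAn^{\chi'}. \tag{4.6}$$

This $\sigma$ is the constant in Theorems 2–4.

PROOF OF THEOREM 3(i). Let $\sigma=0$, and assume $(\mathrm H_\chi)$ with $\chi\le0.51$. Insert (4.3) and (4.6) into (4.4), with $p\ge2/\chi$. This gives

$$\|Y(\Lambda)\|_p\le CA\big(n^\chi k^{-\chi/2}+kn^{\chi'}\big)\le CAn^{\chi-\chi^3/80}.$$

Taking the maximum over blocks as in Lemma 8, we obtain $(\mathrm H_{\chi-\chi^3/160})$. Starting from $0.51$, finitely many iterations reach any positive exponent. Thus $(\mathrm H_\chi)$ holds for all $\chi>0$, with constants depending only on $\chi$ and $p$. □

PROOF OF THEOREM 4. Theorem 1 always applies to an $n$-block with $N=2n+1$ and $\Gamma=200N^3D$. A single site has $H^+=\log(1+1/\delta)$ and $H^-=0$, where $\delta$ is its recovery rate. The analogous statement holds for an edge, with the signs exchanged. Splitting $\Lambda$ into columns by (1.3), and using (1.5), we get

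$$R(\Lambda)\ge|X_\Gamma(\Lambda)|\ge|S|-Cn^4\log(n+A),\qquad S\equiv\sum_{x=1}^n\log\frac{\delta_x}{\lambda_cb_{x+1/2}}.$$

The variable $S-\mathbf ES$ has second moment at least $a^2A^2n$ and fourth moment at most $CA^4n^2$. By Hölder's inequality,

$$\mathbf E|S|\ge\tfrac12\mathbf E|S-\mathbf ES|\ge ca^3A\sqrt n.$$

If $\sigma=0$, the preceding proof gives $\mathbf ER(\Lambda)\le C'An^{1/4}$, with $C'$ absolute. Fix $n=n(a)$ such that $ca^3\sqrt n\ge2C'n^{1/4}$. For large $A$ the two bounds are incompatible. □

4.3. *Brownian approximation.* Constants may now depend on the law of the environment.

PROOF OF THEOREM 2. Define $Y$ with $\chi=0.51$. Let $J_j$, $j\ge0$, be the block of cells with $j^{1000}\le x<(j+1)^{1000}$, and let $m_j$ be its size. The variables $\zeta_j\equiv Y(J_j)-\mathbf EY(J_j)$ are independent. For all $p$ and $\varepsilon>0$,

$$\|\zeta_j\|_p\le Cm_j^{1/2+\varepsilon},\qquad\mathbf E\zeta_j^2=\sigma^2m_j+O(m_j^{0.997}).$$

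The interval $[0,n]$ meets $O(n^{0.001})$ of these blocks, each of size $O(n^{0.999})$.

For $0\le x\le n$, let $S(x)$ be the sum of the $\zeta_j$ with $J_j\subset[0,x)$. Make the same construction on the negative half-line, with $S(x)$ equal to minus the corresponding sum. We apply (4.1) at the ends of the $J_j$, bound the means by (4.3), and bound incomplete blocks by $R+\Delta$. With overwhelming probability this gives

$$Y([x,y))=S(y)-S(x)+O(n^{0.4996})\qquad\text{for all integers }-n\le x<y\le n. \tag{4.7}$$

By Skorokhod's embedding, the $\zeta_j$ are the increments of a Brownian motion $W$ over consecutive time intervals of independent lengths $t_j$. These satisfy $\mathbf Et_j=\mathbf E\zeta_j^2$ and $\|t_j\|_p\le C\|\zeta_j\|_{2p}^2$. By Rosenthal's inequality, with overwhelming probability the time corresponding to $S(x)$ is $\sigma^2x+O(n^{0.9996})$ for all $0\le x\le n$. The modulus of continuity of $W$ then gives, with overwhelming probability,

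$$\max_{0\le x\le n}|S(x)-W(\sigma^2x)|\le n^{0.49985}.$$

Use an independent Brownian motion on the negative half-line, and set $V(x)=W(\sigma^2x)$. Now (1.6) follows from (4.1) and (4.7). □

By Lévy's theorem, $V^\downarrow([0,n])$ has the law of $\sigma\sqrt n\max_{[0,1]}|B|$, whose mean is $\sigma\sqrt{\pi n/2}$. By (2.1), the variables $\log(1+\tau_n)-\log T_n$ are tight. Together with (1.6) and (2.2), this proves the first two assertions of Theorem 3(ii).

**5. $h$-extrema and the survival probability (proof of (1.7)).** Let $\sigma>0$ and $\gamma=(3-\sqrt5)/2$. We read the dynamics from the $h$-extrema of the approximating Brownian motion, as is done for Sinai's walk in, for example, [2].

A point $x$ is an *$h$-minimum* of $V$ if there are $a<x<b$ with $V(x)=\min_{[a,b]}V$ and $V(a)\wedge V(b)\ge V(x)+h$. An *$h$-maximum* is an $h$-minimum of $-V$. The intervals between consecutive $h$-extrema are the *$h$-slopes*, and the one containing $0$ is *central*. The *height* of a slope is the modulus of the increment of $V$ across it.

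We use the following facts from [18] and [4], Section 3. The $h$-slopes are alternately ascending and descending, and have height at least $h$. On each of them $V$ takes its extreme values at the endpoints, and makes no move larger than $h$ in the opposite direction. The heights are independent and continuously distributed, so almost surely there are no ties. When $h$ passes the height of a slope, that slope merges with its two neighbors. In particular, the central slope changes direction exactly when $h$ passes its own height.

Let $k(x)$ be the number of changes of direction of the central slope for $h\in[1,x]$.

PROPOSITION 3 (Cheliotis [4]). *As $x\to\infty$, $x^\gamma\,\mathbf P(k(x)=0)$ converges to a positive constant. For $0<z<1$,*

$$\mathbf Ez^{k(x)}=O\big(x^{-(3-\sqrt{5+4z})/2}\big).$$

Taking $z$ small, we see that $\mathbf P(k(x)\le1)\le x^{-\gamma+o(1)}$. We shall also use that an interval of length $h^2$ contains an $h$-extremum on an event of fixed positive probability, determined by the increments of $V$ in that interval.

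5.1. *Upper bound.* We absorb the error in (1.6) by a drift of finite energy, a device used for persistence problems in [1]. Let $f(0)=0$ and $f'(x)=(1+|x|)^{-(1+\eta)/2}$, and put $\tilde V\equiv V-f$. Since $f'\in L^2$, the Cameron–Martin theorem and Hölder's inequality give

$$\mathbf P(\tilde V\in E)\le C_\varepsilon\,\mathbf P(V\in E)^{1-\varepsilon} \tag{5.1}$$

for every event $E$ and every $\varepsilon\in(0,1)$.

Fix $\varepsilon<\eta/4$, and let $h_0=(\log t)^\varepsilon$ and $h_1=\frac12\log t$. Outside an event of probability $O(h_0^{-p})$ for every $p$, the following statements hold for all $h\ge h_0$:

- the central $h$-slope of $\tilde V$ and its two neighbors lie in $[-h^{2+\varepsilon},h^{2+\varepsilon}]$;
- each of these slopes has length at least $h^{2-\varepsilon}$;
- (1.6) holds with $n=\lceil h^{2+\varepsilon}\rceil$.

Indeed, for $V$ the first statement follows from independent trials for extrema, and the second from the modulus of continuity, both applied on dyadic ranges of $h$. They pass to $\tilde V$ by (5.1).

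Suppose also that the central slope of $\tilde V$ turns from descending to ascending at some $h\in[h_0,h_1]$. At this level it has height $h$, and its neighbors $I_-$ and $I_+$ are ascending. The union $I$ of the three slopes satisfies $\tilde V^\downarrow(I)=h$. Since $f$ is increasing,

$$V^\downarrow(I)\le h,\qquad V^\uparrow(I_\pm)\ge h+h^{2-\varepsilon}f'(h^{2+\varepsilon})\ge h+ch^{1-\eta-2\varepsilon}.$$

The error in (1.6) is $O(h^{1-2\eta+\varepsilon})$, which is of smaller order than this gain. So for large $t$ we have $H^-(I_\pm)\ge H^+(I)+2\sqrt h$. Apply Lemma 2(i) with $\log w=H^+(I)+\sqrt h\le\log t$. It gives $P(\xi_t\ne\varnothing)\le5e^{-\sqrt{h_0}}$.

If there is no such $h$, then the central slope of $\tilde V$ changes direction at most once in $[h_0,h_1]$. By scaling, Proposition 3 and (5.1), this has probability at most $(\log t)^{-\gamma(1-\varepsilon)^2+o(1)}$. Letting $\varepsilon\downarrow0$ proves the upper bound.

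5.2. *Lower bound.* We construct an event that carries the infection over a fixed ratio of scales, and then repeat it.

Fix $\varepsilon\in(0,1/4)$ and an integer $K$. Call $h$ *confined* if the central $h$-slope of $V$ lies in $D_h\equiv[-Kh^2,Kh^2]$. This is implied by an event of probability at least $1-2e^{-c(K-1)}$, determined by the increments of $V$ on $[h^2,Kh^2]$ and $[-Kh^2,-h^2]$. For the levels $h=K^{i/2}$ these events are independent. Choose $K=K(\varepsilon)$ large. Then, with probability $1-O(1/x)$, each of the ranges $[1,x^\varepsilon]$ and $[x^{1-\varepsilon},x]$ contains a confined level of this form.

By Proposition 3 and symmetry, the central slope is descending throughout $[1,x]$ with probability at least $cx^{-\gamma}$. There are $O(\log^2x)$ possible pairs of confined levels. Choosing the most likely pair and rescaling, we find for large $x$ a number $\rho\in[x^{1-2\varepsilon},x]$ such that the event

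$$\mathcal E\equiv\{1\text{ and }\rho\text{ are confined, and the central }h\text{-slope is descending for all }h\in[1,\rho]\}$$

satisfies

$$\mathbf P(\mathcal E)\ge cx^{-\gamma}/\log^2x. \tag{5.2}$$

Keep $x$ and $\rho$ fixed. Let $E_u$ be the event that some infection path runs from time $0$ to time $e^{\rho u}$ in $D_{\rho u}$, and stays in $D_u$ until time $e^u$. Let $E'_u$ be the event that infection paths cross $D_u$ in both directions during $[e^u/2,e^u]$. We claim that

$$\liminf_{u\to\infty}\mathbb P(E_u)\ge\mathbf P(\mathcal E),\qquad\liminf_{u\to\infty}\mathbb P(E'_u)\ge c_K\equiv\mathbf P\big(V^\uparrow(D_1)<1\big)>0. \tag{5.3}$$

The second bound follows from (1.6), (2.1) and scaling. For the first, work on $\mathcal E$, and let $S_1\subset\dots\subset S_m$ be the distinct central slopes for $h\in[1,\rho]$. Let $l_i$ be the level at which $S_{i+1}$ replaces $S_i$. Since there are no ties, almost surely

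$$V^\uparrow(S_{i+1})\le l_i<V^\downarrow(S_i)\quad(i<m),\qquad l_m\equiv\rho<V^\downarrow(S_m).$$

Choose $g_1<\dots<g_m$, as functions of the path, with $l_i<g_i<V^\downarrow(S_i)$.

Now make this construction for $V(u^2\cdot)/u$, which has the law of $V$. Apply Lemma 2(ii) with $I_i=u^2S_i$ and $w_i=e^{g_iu}$. The error in (1.6) on $D_{\rho u}$ is $o(u)$, while the finitely many positive margins above have a law independent of $u$. Hence the failure bound in Lemma 2(ii) tends to zero in probability. Since $g_1>1$ and $g_m>\rho$, this proves (5.3).

Take $u_0$ large and put $u_j=\rho^ju_0$. Suppose that the origin has no recovery mark before time $e^{u_0}$, and that $E_{u_i}\cap E'_{u_i}$ occurs for all $i<j$. The paths given by $E_{u_{i-1}}$ and $E_{u_i}$ both run through $D_{u_i}\times[0,e^{u_i}]$. So $E'_{u_i}$ lets us switch from the first to the second. For $i=0$ we switch from the vertical line above the origin. It follows that the infection is alive at time $e^{u_j}$.

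All these events are increasing in the arrows and decreasing in the recovery marks. Their $P$-probabilities are increasing functions of the independent variables $b_e$ and $-\delta_x$. Applying the Harris–FKG inequality first under $P$ and then under $\mathbf P$, we obtain, for some $c_0>0$ independent of $j$,

$$\mathbb P\big(\xi_{\exp(u_j)}\ne\varnothing\big)\ge c_0\big(c_K\mathbf P(\mathcal E)/2\big)^j.$$

By monotonicity in $t$ and (5.2),

$$\limsup_{t\to\infty}\frac{-\log\mathbb P(\xi_t\ne\varnothing)}{\log\log t}\le\frac{\gamma\log x+2\log\log x+C(K)}{(1-2\varepsilon)\log x}.$$

Let $x\to\infty$ and then $\varepsilon\downarrow0$. This completes the proof of Theorem 3. □

## APPENDIX: PROOFS OF LEMMAS 1 AND 4

Both lemmas reduce to statements about finite planar graphs. Cut the time range of the rectangle into $m$ equal slots. Let $\mathcal G^s$ be the grid whose vertices are the endpoints of the slots on the $s$-lanes, with neighbors joined by directed bonds in both directions. A vertical bond is open if the corresponding motion is allowed throughout its slot. A horizontal bond at the top of a slot is open if the corresponding jump is allowed at some time in that slot. Distinct bonds are deterministic or depend on different marks, so their states are independent.

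Fix the times of two endpoints. Outside an event of probability $O(1/m)$, uniformly in these times, all marks are at least three slots away from each other, from the two times, and from the top and bottom. Connections by $s$-paths then agree with connections between the nearest vertices of $\mathcal G^s$. It therefore suffices to argue on the grid and let $m\to\infty$.

PROOF OF LEMMA 1. Up to displacements by half a slot, $\mathcal G^-$ is the planar dual of $\mathcal G^+$. A dual bond is open exactly when the bond of $\mathcal G^+$ that crosses it from its right to its left is closed. Thus no open path of $\mathcal G^+$ crosses an open dual path from right to left. Conversely, the boundary of the set reachable from one side of the rectangle, traversed with that set on the right, consists of open dual bonds.

Apply this to the bottom, the left side and the right side. There is no bottom-to-top infection path exactly when there is a $-$crossing. There is no left-to-right infection path exactly when a $-$path runs from top to bottom. There is no right-to-left infection path exactly when a $-$path runs from bottom to top. The last two events have equal probability, as noted in Section 2. □

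PROOF OF LEMMA 4. Let $\mathcal K$ be the set of vertices outside the lane $y$ from which $q$ can be reached without visiting that lane. Let $\mathcal B$ be the set of vertices on the lane $y$ that have an open bond into $\mathcal K$. The event that $(\mathcal K,\mathcal B)$ takes a given value depends only on the bonds that end in $\mathcal K$. We condition on such a value with $p\notin\mathcal K$.

Let $\mathcal C$ be the component of $p$ in the undirected grid with $\mathcal K\cup\mathcal B$ removed. Let $\mathcal B_0$ be the set of vertices of $\mathcal B$ adjacent to $\mathcal C$. We claim that $|\mathcal B_0|\le2$. Add a vertex $o$ to the right of the rectangle and join it to every vertex of the lane $y$. The graph remains planar. The sets $\mathcal K$, $\mathcal C$ and $\{o\}$ are connected and disjoint, and each of them is adjacent to every vertex of $\mathcal B_0$. Three vertices in $\mathcal B_0$ would therefore give a $K_{3,3}$ minor, which is impossible.

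An open path from $p$ to $q$ can enter $\mathcal K$ only from $\mathcal B$. Stopped at its first visit to $\mathcal B$, it ends in $\mathcal B_0$ and uses no bond that ends in $\mathcal K$. The bonds that it uses are thus independent of the conditioning. Hence the conditional probability of $p\to q$ is at most

$$\sum_{v\in\mathcal B_0}P(p\to v)\le2\max_{v\text{ on the lane }y}P(p\to v).$$

This proves the first inequality. The second follows by reversing all bonds and using the lane $x$. □
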